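\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\frD}{\mathfrak{D}}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\ad}{ad}
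\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The count of $\Spin(7)$-instantons]{The count of $\Spin(7)$-instantons is not an invariant of manifolds with holonomy $\Spin(7)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC. Primary: 53C07. Secondary: 53C29, 53C38, 14J60.}
\keywords{$\Spin(7)$-instanton, moduli space, deformation invariance}

\begin{abstract}
We construct a path of metrics with holonomy $\Spin(7)$ on a closed simply-connected $8$-manifold, and an $\SO(3)$-bundle without reducible connections, which carries a single non-degenerate $\Spin(7)$-instanton at one end of the path and none at the other. At both ends there is no singular or bubbled configuration of the same charge. Hence the count proposed by Donaldson and Thomas is not deformation invariant, even modulo $2$, and no correction by such configurations makes it so.
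\end{abstract}

\maketitle

\section{Introduction}

Donaldson and Thomas \cite{DT} proposed to attach invariants to closed manifolds with holonomy $\Spin(7)$ by counting instantons, as one does in dimension four. For this one needs regular moduli spaces, one needs to orient them, and one needs the count to be unchanged when the geometric structure is deformed. Mu\~noz and Shahbazi obtained regularity by perturbations \cite{MS1}, and orientability under a hypothesis on the third cohomology group \cite{MS2}. That hypothesis was later weakened by Joyce and Upmeier \cite{JU}, correcting \cite{CGJ}. This paper is about the third requirement. We show that it fails.

Let $M$ be a closed $8$-manifold with a $\Spin(7)$-structure $\Omega\in\Omega^4(M)$. The structure is \emph{torsion-free} if $d\Omega=0$, and then the holonomy of its metric lies in $\Spin(7)$. A connection $A$ on a principal bundle $P\to M$ is a \emph{$\Spin(7)$-instanton} if
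\begin{equation}\label{eq:inst}
 *F_A=-F_A\wedge\Omega .
\end{equation}
Equivalently $\pi_7F_A=0$, where $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$. We say that $A$ is \emph{non-degenerate} if the elliptic operator
\[
 \frD_A=(d_A^*,\pi_7d_A):\Omega^1(\ad P)\to\Omega^0(\ad P)\oplus\Omega^2_7(\ad P)
\]
is invertible. Such an instanton is a regular point of a zero-dimensional moduli space, and contributes $\pm1$ to the count.

A sequence of instantons may acquire singularities and lose energy along Cayley currents \cite{Tian}. In the approach of Donaldson and Segal \cite{DS}, the jumps that this causes are to be compensated by also counting, with suitable weights, configurations made of an instanton of lower charge and a calibrated cycle. We call these configurations \emph{ideal instantons of type $P$}. Definition \ref{def:ideal} is deliberately broad. It allows singular connections, arbitrary real multiplicities, and every bundle with the same $w_2$ and the same real $p_1$ as $P$. Our result is the following.

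\begin{thm}\label{thm:main}
There exist a closed simply-connected $8$-manifold $M$ with $H^2(M,\ZZ)=0$, an $\SO(3)$-bundle $P\to M$ with $w_2(P)\neq0$, and a path $\Omega_\tau$, $\tau\in[0,1]$, of torsion-free $\Spin(7)$-structures with holonomy equal to $\Spin(7)$, such that:
\begin{enumerate}
\item For $\Omega_0$ there is exactly one ideal instanton of type $P$, up to isomorphism. It is a smooth non-degenerate instanton on $P$.
\item For $\Omega_1$ there is no ideal instanton of type $P$.
\item The same two statements hold for all $\Spin(7)$-structures, torsion-free or not, in $C^\infty$-neighbourhoods of $\Omega_0$ and $\Omega_1$ respectively.
\end{enumerate}
\end{thm}

The conditions $\pi_1(M)=1$, $H^2(M,\ZZ)=0$ and $w_2(P)\ne0$ imply that no bundle with the same $w_2$ as $P$ admits a reducible connection. So reducibles occur in no stratum and for no $\Spin(7)$-structure. Since the count changes parity, orientations play no role either.

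\begin{cor}\label{cor:noinv}
Consider closed manifolds with holonomy $\Spin(7)$ and $\SO(3)$-bundles without reducible connections. There is no function $n(M,\Omega,P)\in\ZZ_2$ that is constant along paths of torsion-free structures and equals the number of instantons whenever all ideal instantons of type $P$ are smooth non-degenerate instantons on $P$.
\end{cor}

We outline the proof. The manifold $M$ comes from Joyce's construction \cite{J1}, applied to a Calabi--Yau orbifold $X$ with one singular point and an antiholomorphic involution $\sigma$. The path is obtained by moving the K\"ahler class. In Section \ref{sec:X} we design $X$ so that it carries a rigid rank two bundle $E$ which is trivial near the singular point and becomes unstable along the path. In Section \ref{sec:sheaves} we classify, at both ends, all semistable reflexive sheaves whose discriminant is at most that of $E$. This determines the ideal instantons on $X/\sigma$ (Section \ref{sec:orb}). The last two sections show that resolving the singular point neither creates nor destroys any. The change of stability on $X$ is an ordinary wall-crossing, caused by a sum of two line bundles. On the simply-connected manifold $M$ this reduction disappears, but the jump remains.

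The closest earlier work is Joyce's heuristic argument \cite[\S8.4]{J3} against the Donaldson--Segal proposal for $G_2$-instantons. It also considers a path with no correction terms at its ends, but it rests on conjectural degenerations. See \cite[Appendix C]{DW} for a discussion of that argument, and \cite{Hay} for the proposed corrections by Seiberg--Witten monopoles. Walpuski \cite{Wal} showed how Fueter sections over Cayley submanifolds produce families of bubbling $\Spin(7)$-instantons. Instantons on Joyce's manifolds were constructed in \cite{Lew,Tan,GPTW}, and the existence part of Lemma \ref{lem:glue} is a simple case of the gluing studied by Tanaka \cite{Tan}. What we add is the determination of the whole compactified moduli space, for two structures in one deformation class.

Our gauge group is $\SO(3)$, and we prove nothing for $\SU(r)$. The theorem does not exclude invariants that depend on a chamber, or that are defined only for restricted classes of manifolds or bundles.

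\section{Ideal instantons}

For a connection $A$ on an $\SO(3)$-bundle, let $q(A)$ be the Chern--Weil form of $-p_1$. We normalize norms so that $q(A)\wedge\Omega=|F_A|^2\vol$ for instantons. A $4$-form $\eta$ is regarded as a $4$-vector by $\eta(\psi)\vol=\eta\wedge\psi$. Let $\cC\subset\Lambda^4$ be the closed convex cone generated by the forms $-\alpha\wedge\alpha$, $\alpha\in\Lambda^2_{21}$. It has the following properties.
\begin{enumerate}
\item[(a)] $|\eta|\le C\,\eta(\Omega)$ for $\eta\in\cC$.
\item[(b)] $\eta(v^\flat\wedge\iota_v\Omega)\le\eta(\Omega)$ for $\eta\in\cC$ and every unit vector $v$.
\item[(c)] The simple unit vectors in $\cC$ are the Cayley planes.
\item[(d)] If $\Omega=\frac12\omega^2+\re\theta$ comes from an $\SU(4)$-structure, then $\eta(\re\theta)\geq0$ on $\cC$. For $\eta=-\alpha\wedge\alpha$, equality means that $\alpha$ is primitive of type $(1,1)$. For a Cayley plane, it means that the plane is complex.
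\end{enumerate}
Property (a) is clear. For (b), the difference of the two sides is $2|\iota_v\alpha|^2$ when $\eta=-\alpha\wedge\alpha$. For (c), anti-self-dual forms on the normal space of a Cayley plane lie in $\Lambda^2_{21}$, so Cayley planes belong to $\cC$. Conversely, $\eta(\Omega')\le\eta(\Omega)$ on $\cC$ for every $\Spin(7)$-form $\Omega'$ with the same metric and orientation, and each $4$-plane is calibrated by some such $\Omega'$. Finally, (d) follows from Wirtinger's inequality and from $-\alpha\wedge\alpha\wedge\re\theta=2|\alpha^{2,0}+\alpha^{0,2}|^2\vol$.

A \emph{Cayley current} is a current $Z(\psi)=\int\psi(\eta)\,d\nu(\eta)$, where $\nu$ is a finite positive measure on the bundle of Cayley planes.

\begin{definition}\label{def:ideal}
An \emph{ideal instanton} is a pair $(A,Z)$ such that:
\begin{itemize}
\item $A$ is an instanton of finite energy on an $\SO(3)$-bundle $P'$ over the complement of a closed set $S$ of finite Hausdorff measure $\cH^4$;
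\item $Z$ is a Cayley current, and the current $T=q(A)+Z$ is closed.
\end{itemize}
Its \emph{energy measure} is $\mu(f)=T(f\Omega)$. It is \emph{of type $P$} if $w_2(P')=w_2(P)|_{M\setminus S}$ and $T(\psi)=-\langle p_1(P)\cup[\psi],[M]\rangle$ for all closed $4$-forms $\psi$.
\end{definition}

We identify two ideal instantons if their currents $Z$ agree and their connections are isomorphic outside a closed set of finite $\cH^4$-measure. Removing such a set does not change $\pi_1$ or $H^2$. An ideal instanton is \emph{smooth} if $Z=0$ and $A$ extends smoothly over $S$.

\begin{lemma}\label{lem:eps}
There are constants $\epsilon,C,C_k>0$, uniform for $\Spin(7)$-structures of uniformly bounded geometry, such that for every ideal instanton and all $r\le\epsilon$:
\begin{enumerate}
\item $e^{Cr}r^{-4}\mu(B_r(x))$ is non-decreasing in $r$.
\item If $r^{-4}\mu(B_r(x))\le\epsilon$, then $A$ extends smoothly over $B_{\epsilon r}(x)$, and there $r^{2+k}|\nabla^kF_A|\le C_k\,(r^{-4}\mu(B_r(x)))^{1/2}$.
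\end{enumerate}
\end{lemma}

\begin{proof}
In normal coordinates, $\Omega$ differs by $O(r)$ from the constant form $\Omega_x=d\varphi$, where $\varphi=\frac r4\iota_{\partial_r}\Omega_x$. Since $T$ is closed, $T(f\Omega_x)=-T(df\wedge\varphi)$ for every radial cut-off function $f$. By (a) and (b),
\[
 \mu(B_r)\le(1+Cr)\,\frac r4\,\frac{d}{dr}\mu(B_r)
\]
in the sense of distributions. This gives (1).

In the situation of (2), part (1) shows that the Morrey norm $\sup r^{-4}\int_{B_r}|F_A|^2$ is small on a smaller ball. The removable singularity theorem says that a solution with small Morrey norm, on the trivial bundle over the complement of a closed set of finite $\cH^4$-measure, extends smoothly after a gauge transformation. See \cite{TT,SU}, and \cite{CW} when $d\Omega\ne0$.

We must check that our bundle is trivial. The first step of the proofs in \cite[Theorem 10]{SU} and \cite{CW} bounds $|F_A|$, using only a differential inequality for this function, so it applies to any bundle. Now take the radial gauge from a point outside $S$. It is defined off the shadow of $S$, a closed set with $\cH^6=0$, and its connection form is bounded. Its transition functions to smooth local trivializations have bounded derivative, so they extend as Lipschitz maps across the shadow, away from $S$. Hence the bundle is trivial and $A$ extends. The estimates are then the $\epsilon$-regularity theorem for smooth solutions \cite[\S2]{CW}.
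\end{proof}

The next lemma is a version of Tian's compactness theorem \cite{Tian}.

\begin{lemma}\label{lem:cpt}
Let $\Omega_n\to\Omega$ smoothly on compact subsets of an $8$-manifold, and let $(A_n,Z_n)$ be ideal instantons for $\Omega_n$ with bounded total energy. After passing to a subsequence, there is an ideal instanton $(A,Z)$ for $\Omega$ such that $T_n\to T$ weakly. Away from a closed set $S$ of finite $\cH^4$-measure, $A_n\to A$ smoothly on compact sets, modulo bundle isomorphisms. If $T$ is a bounded form, one can take $S=\emptyset$.
\end{lemma}

\begin{proof}
By (a) we may assume that $T_n\to T$ and $\mu_n\to\mu$, where $T$ is closed and $T=\eta\mu$ with $\eta\in\cC$. By monotonicity, the density $\Theta(x)=\lim r^{-4}\mu(B_r(x))$ exists and is upper semicontinuous. So $S=\{\Theta\ge\epsilon/2\}$ is closed and has finite $\cH^4$-measure, and it is empty if $T$ is a bounded form. Off $S$, Lemma \ref{lem:eps} and Uhlenbeck's theorem \cite{Uhl} give a subsequence with $A_n\to A$. There $T-q(A)=\lim Z_n$ is a Cayley current.

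It remains to show that $\eta(x)$ is simple for $\mu$-almost every $x\in S$, since then (c) applies. At a Lebesgue point $x$ of $\eta$, the rescalings of $\mu$ subconverge to a measure $\nu$ with $\nu(B_r(0))=\Theta(x)r^4$, and the current $\eta(x)\nu$ is closed. Closedness means that $\nu$ is invariant under translations by the smallest subspace $\Pi$ with $\eta(x)\in\Lambda^4\Pi$. Then $\nu(B_r(0))=O(r^{\dim\Pi})$ as $r\to0$. Hence $\dim\Pi=4$.
\end{proof}

\section{The Calabi--Yau orbifold $X$}\label{sec:X}

Let $V$ be the blow-up of $\PP^3$ along a line. It is the quotient of
\[
 \{(u_0,u_1,e,y_1,y_2)\in\CC^5 \mid (u_0,u_1,e)\ne0,\ (y_1,y_2)\ne0\}
\]
by $(\CC^*)^2$, acting with characters $(\lambda_1,\lambda_1,\lambda_2,\lambda_1\lambda_2^{-1},\lambda_1\lambda_2^{-1})$. The blow-down is $[u_0:u_1:ey_1:ey_2]$, and $[y_1:y_2]$ makes $V$ a $\PP^2$-bundle over $\PP^1$. The classes $u$ of $\{u_0=0\}$ and $y$ of $\{y_1=0\}$ form a basis of the Picard group, and both are base-point free. The class $\kappa=-K_V=3u+y$ is very ample, and
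\begin{equation}\label{eq:V}
 u^3=u^2y=1,\quad y^2=0,\quad u\kappa^2=15,\quad y\kappa^2=9,\quad\kappa^3=54 .
\end{equation}

The character of $\kappa$ is $\lambda_1^4\lambda_2^{-1}$. Its kernel is a copy of $\CC^*$ acting with weights $(1,1,4,-3,-3)$, and the affine cone over $(V,\kappa)$ is $\CC^5/\!/\CC^*$. This cone has the small modification
\[
 V^+=\{(u_0,u_1,e)\ne0\}/\CC^* ,
\]
the total space of $\cO(-3)^{\oplus2}$ over $\Gamma=\PP(1,1,4)$. The map from $V^+$ to the cone contracts $\Gamma$ to the vertex and is an isomorphism elsewhere. The only singular point of $V^+$ is $p=[0:0:1:0:0]$, and it is modelled on $\CC^4/\langle i\rangle$.

The square of the map
\[
 \sigma(u_0,u_1,e,y_1,y_2)=(-\bar u_1,\bar u_0,\bar e,-\bar y_2,\bar y_1)
\]
is the action of $-1\in\CC^*$. So $\sigma$ induces antiholomorphic involutions of $V$, of the cone and of $V^+$. It has no fixed point on $V$, and it fixes only $p$ on $V^+$.

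Let $\hat V$ be the projective cone over $(V,\kappa)$, with cone coordinate $w$. Let $X_0\to\hat V$ be the double cover
\[
 z^2=w^4+b_1w^3+b_2w^2+b_3w+b_4 ,
\]
where $b_j\in H^0(V,j\kappa)$ are general $\sigma$-invariant sections. The branch divisor $R$ is smooth and misses the vertex. So $X_0$ has two singular points $o_1,o_2$, both fixed by $\sigma$, near which $X_0\to\hat V$ is a local isomorphism.

Blowing up both points gives a smooth fourfold $\tilde X$. It is a double cover of the $\PP^1$-bundle $\PP(\cO\oplus\kappa)$ branched along a divisor in $|-2K|$, so $K_{\tilde X}$ is trivial. The projection $\tilde X\to V$ is an elliptic fibration. The exceptional divisors $D_1,D_2$ are disjoint sections, with normal bundle $-\kappa$.

We define $X\to X_0$ by blowing up $o_2$ and performing the modification $V^+$ at $o_1$. Thus $X$ contains the surface $\Gamma$ and the divisor $D=D_2\cong V$, these are disjoint, and $X\setminus\Gamma=\tilde X\setminus D_1$. All sheaves on $X$ will be orbifold sheaves. The pull-backs of $u$ and $y$ extend to line bundles $U$ and $Y$ on $X$, which restrict to $\cO(1)$ and $\cO(-3)$ on $\Gamma$. Put
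\[
 G=3U+Y,\qquad H=G+D,\qquad L=2Y-D .
\]
Then $H$ is the pull-back of the ample hyperplane class of $X_0$. The sections $y_1,y_2$ of $Y$ cut out $\Gamma$, so $Y^2=\Gamma$.

\begin{prop}\label{prop:X}
The orbifold $X$ is projective with trivial canonical bundle. The point $p$ is its only singular point, and the only fixed point of $\sigma$. Moreover:
\begin{enumerate}
\item $X\setminus p$ and the smooth locus of $X_0$ are simply-connected.
\item $U,Y,D$ form a basis of $H^2(X\setminus p,\ZZ)$ and of the Picard group of $X$, and $H^j(X,\cO)=0$ for $j=1,2,3$.
\item $H,G,U$ are nef, and their combinations with positive coefficients are ample.
\end{enumerate}
\end{prop}

\begin{proof}
The canonical bundle is trivial off $\Gamma$, which has codimension two. There is no fixed point in $X\setminus\Gamma$, since this set maps equivariantly to $V$.

The threefold $R$ is an ample divisor in both $X_0$ and $\hat V$, and it misses their isolated singularities. By the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM}, the inclusions of $R$ into the two smooth loci are $3$-connected. The smooth locus of $\hat V$ is a line bundle over $V$. So the smooth locus of $X_0$, which is $X\setminus(\Gamma\cup D)$, is simply-connected and has $H^2=\ZZ u\oplus\ZZ y$. Adding $D$ adds one generator, and adding $\Gamma\setminus p$ adds none. As $H^2$ is spanned by divisors, $H^2(X,\cO)=0$. This gives (1) and (2), using Serre duality for $j=3$.

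The bundles $U$ and $G$ have no base points off $\Gamma$, and they are nef on $\Gamma$. Hence they are nef. The class $U-D$ is ample on $D$ and on $\Gamma$, so $H+\varepsilon(U-D)=(1-\varepsilon)H+\varepsilon G+\varepsilon U$ is ample for small $\varepsilon>0$. This proves (3) and the projectivity of $X$.
\end{proof}

\begin{lemma}\label{lem:int}
Let $\xi=2aU+2bY+kD$, $m=5a+3b$ and $\Delta_0=D(4Y-D)=4\Gamma-L^2$. Then
\begin{gather*}
 (\Delta_0+\xi^2)H^2=16a(m-3a),\\
 (\Delta_0+\xi^2)G^2=8a(m-3a)+12km-54k^2+90,\\
 \xi\,(H-sD)^3=6\big((2-s^3)m+9ks^3\big).
\end{gather*}
\end{lemma}

\begin{proof}
Both $H$ and $D$ are represented by divisors disjoint from $\Gamma$, so we may compute on $\tilde X$. There $H=D_1+D_2+\kappa$ and $G=D_1+\kappa$, while $HD_j=GD_1=0$ and $G|_D=\kappa$. Therefore $H^n=\kappa^n+\kappa^{n-1}(D_1+D_2)$ and $G^2=\kappa^2+\kappa D_1$. For $\zeta=2au+2by$, \eqref{eq:V} gives $\zeta^2\kappa=8a(m-3a)$ and $\zeta\kappa^2=6m$. It also gives $\Delta_0G^2=4y\kappa^2+\kappa^3=90$. The formulas follow by expanding.
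\end{proof}

In particular $L(H-sD)^3=36(1-2s^3)$, which changes sign between $s=\frac12$ and $s=\frac9{10}$.

\section{Semistable sheaves on $X$}\label{sec:sheaves}

Stability will mean slope stability, and $\Delta=4c_2-c_1^2$. Let $\cL=\cO_D(y)$, and define $E$ by the evaluation sequence
\begin{equation}\label{eq:E}
 0\to E\to H^0(\cL)\otimes\cO_X=\cO^{\oplus2}\to\cL\to0 .
\end{equation}
It is a rank two vector bundle, trivial off $D$, with $c_1(E)=-D$ and $\Delta(E)=\Delta_0$. Up to a shift it is a spherical twist of $\cL$ in the sense of \cite{ST}, which explains its rigidity.

\begin{lemma}\label{lem:coh}
$H^j(X,\End_0E)=0$ for all $j$, and $H^1(X,L)=0$.
\end{lemma}

\begin{proof}
The sheaf $\cL$ has no higher cohomology. Since $D$ has normal bundle $K_D$, the group $\Ext^j(\cL,\cL)$ is $\CC$ for $j=0,4$ and zero otherwise. By \eqref{eq:E} and Serre duality, $\Ext^*(E,\cO)$ is $\CC^2$ in degree zero. Applying $\Hom(-,\cL)$ to \eqref{eq:E}, we find that $\Ext^1(E,\cL)=0$ and that $\Hom(\cO^{\oplus2},\cL)\to\Hom(E,\cL)=\CC^3$ is onto. Applying $\Hom(E,-)$ now gives $\Hom(E,E)=\CC$ and $\Ext^1(E,E)=\Ext^2(E,E)=0$. Serre duality completes the first claim.

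The group $H^1(X,L)$ injects into
\[
 H^1(X\setminus\Gamma,L)=\varinjlim_j H^1(\tilde X,2y-D_2+jD_1).
\]
The Leray sequence of $\tilde X\to V$ gives $H^1(\tilde X,2y)=0$, because $H^1(V,2y)=H^0(V,2y-\kappa)=0$. Sections of $2y$ on $D_2$ extend to $\tilde X$, so the term with $j=0$ vanishes. For $j\ge1$ the class $2y-j\kappa$ has negative degree on the planes of $V\to\PP^1$, so $H^1(D_1,2y-j\kappa)=0$. All the terms then vanish by induction.
\end{proof}

We call a rank two reflexive sheaf $\cE$ \emph{subordinate} if $c_1(\cE)\equiv D$ modulo $2$ and $\Delta(\cE)\alpha\beta\le\Delta_0\alpha\beta$ for all nef classes $\alpha,\beta$. Every saturated rank one subsheaf $\cN\subset\cE$ is a line bundle, and gives a sequence
\begin{equation}\label{eq:serre}
 0\to\cN\to\cE\to\cN'\otimes I_\Sigma\to0,
\end{equation}
where $\Sigma$ is empty or of pure codimension two. We call $\xi=c_1(\cN')-c_1(\cN)$ a \emph{test class} of $\cE$. The sheaf is $\omega$-semistable if and only if $\xi\omega^3\ge0$ for all its test classes. We have $\Delta(\cE)=4\Sigma-\xi^2$. So, if $\cE$ is subordinate, then $\xi=2aU+2bY+kD$ with $k$ odd, and
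\begin{equation}\label{eq:pos}
 (\Delta_0+\xi^2)\alpha\beta\ge4\Sigma\alpha\beta\ge0\qquad\text{for nef }\alpha,\beta .
\end{equation}
Consider the ample classes $\omega_s=H-sD+\delta U$, for $s\in[\frac12,\frac9{10}]$ and $\delta>0$.

\begin{lemma}\label{lem:walls}
A test class of a subordinate sheaf with $m=0$ equals $\pm D$. There is $\delta>0$ such that $L\omega_{1/2}^3>0>L\omega_{9/10}^3$, and such that $\xi\omega_s^3$ has the sign of $m$ for every $s$ and every test class $\xi\ne\pm D,\pm L$ of a subordinate sheaf.
\end{lemma}

\begin{proof}
We use only Lemma \ref{lem:int} and \eqref{eq:pos}, so we may replace $\xi$ by $-\xi$ and assume $m\ge0$. The first inequality gives $0\le a\le m/3$. If $m=0$, then $a=b=0$, and the second gives $k=\pm1$.

Suppose that $m>0$ and $k=-n<0$. As $8a(m-3a)\le\frac23m^2$, the second inequality gives
\[
 \tfrac23m^2-12nm-54n^2+90\ge0 .
\]
If $n\ge3$, then $m>18n$. If $n=1$, then $m\ge15$ or $m\le3$. The only solution of $0<5a+3b\le3$ with $0\le a\le m/3$ is $(a,b)=(0,1)$, which gives $\xi=L$.

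So in all the remaining cases either $k>0$ or $m\ge15|k|$. By Lemma \ref{lem:int}, $\xi(H-sD)^3\ge c\,(m+|k|)\ge c'|\xi|$, with $c,c'>0$ independent of $\xi$ and $s$. Adding $\delta U$ changes this number by $O(\delta|\xi|)$.
\end{proof}

We fix such a $\delta$ from now on.

\begin{prop}\label{prop:class}
The bundle $E$ is $\omega_{1/2}$-stable. Every $\omega_{1/2}$-semistable subordinate sheaf is the tensor product of $E$ with a line bundle. No subordinate sheaf is $\omega_{9/10}$-semistable.
\end{prop}

\begin{proof}
A line subsheaf of $E\subset\cO^{\oplus2}$ has the form $\cO(-F)$ with $F$ effective, and $F\ne0$ because $H^0(E)=0$. Its test class is $\xi=2F-D$, so $12m=\xi H^3\ge0$ and $\xi\neq-D$. By Lemma \ref{lem:walls}, $E$ is $\omega_{1/2}$-stable. On the other hand $(-y_2,y_1)$ embeds $\cO(-Y)$ in $E$ with test class $L$, so $E$ is not $\omega_{9/10}$-semistable.

Now let $\cE$ be subordinate and $\omega_s$-semistable, with $s=\frac12$ or $\frac9{10}$. It suffices to show that $\cE$ is a twist of $E$.

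\emph{Step 1: $-L$ is not a test class of $\cE$.} Suppose it is. Then $s=\frac9{10}$, and \eqref{eq:pos} reads $\Sigma\alpha\beta\le\Gamma\alpha\beta$. Taking $\alpha=\beta=H$ shows that $\Sigma$ is supported in $\Gamma\cup D$. Taking $G$, which is ample on $D$, excludes components in $D$. Taking $U$ bounds the multiplicity of $\Gamma$ by one. So $\Sigma=\Gamma$ or $\Sigma=\emptyset$.

If $\Sigma=\Gamma$, the local extension class of \eqref{eq:serre} is a section of $\det N_\Gamma\otimes L|_\Gamma=\cO(-12)$, and so it vanishes. Then $I_\Gamma$ is locally a summand of $\cE$, which contradicts reflexivity. If $\Sigma=\emptyset$, then \eqref{eq:serre} splits since $H^1(X,L)=0$. Then $L$ is also a test class, which contradicts semistability.

\emph{Step 2: $\cE$ is trivial off $D$, up to a twist.} Twist so that $c_1(\cE)=-D$. By Step 1 and Lemma \ref{lem:walls}, all test classes have $\xi H^3=12m\ge0$. So $\cE$ induces an $H$-semistable reflexive sheaf on $X_0$ with $c_1=0$. Since $\Delta(\cE)H^2\le\Delta_0H^2=0$, Bogomolov's inequality gives $c_2H^2=0$.

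On a projective variety with klt singularities which is smooth in codimension two, a semistable reflexive sheaf with these vanishing Chern numbers becomes locally free and flat on a finite cover that is \'etale in codimension one \cite{GKP}. The variety $X_0$ has isolated canonical singularities, and its smooth locus is simply-connected. So the sheaf is trivial on $X_0$. As $\Gamma$ has codimension two, $\cE$ is trivial on $X\setminus D$.

\emph{Step 3: the modification along $D$.} After twisting by a multiple of $D$, we have $\cE\subset\cO^{\oplus2}$ and $\cE\not\subset\cO(-D)^{\oplus2}$. Then $c_1(\cE)=-nD$ with $n$ odd. Over the local ring of the generic point of $D$, with uniformizer $h$, the sheaf $\cE$ is spanned by $v_1$ and $h^nv_2$ for some basis $v_1,v_2$. A constant vector that is not proportional to $v_1$ modulo $h$ defines a saturated subsheaf $\cO(-nD)\subset\cE$. Its test class is $nD$, so $n=1$ by Lemma \ref{lem:walls}.

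The quotient $\cQ=\cO^{\oplus2}/\cE$ is pure because $\cE$ is reflexive. So it is a torsion-free sheaf of rank one on $D$, generated by two sections. Its double dual is $\cO_D(f)$, where $f=a'u+b'y$ moves without fixed components. Intersecting with the lines in the planes of $V\to\PP^1$, and with the curves contracted by $V\to\PP^3$, gives $a',b'\ge0$. We have $\Delta(\cE)=4i_*f-D^2$, where $i:D\to X$ is the inclusion. So $\Delta(\cE)G^2\le\Delta_0G^2$ says that $15a'+9b'\le9$.

If $f=0$, then $\cE$ contains a constant section. Its test class is $-D$, which contradicts semistability. Hence $f=y$. The two sections then span $H^0(\cL)$, so $\cQ=\cL$ and $\cE\cong E$.
\end{proof}

\section{Instantons on the orbifold $X/\sigma$}\label{sec:orb}

The involution $\sigma$ acts as $-1$ on $H^2(X,\RR)$. So the Ricci-flat K\"ahler form $\omega$ in the class $\omega_s$ satisfies $\sigma^*\omega=-\omega$. Choose a normalized holomorphic volume form $\theta$ with $\sigma^*\theta=\bar\theta$, continuously in $s$. Then $\Omega^s=\frac12\omega^2+\re\theta$ descends to a torsion-free $\Spin(7)$-structure on $M_\orb=X/\sigma$. The singular point $p$ is modelled on $\RR^8/Q_8$, where $Q_8$ is the quaternion group \cite[\S5.1]{J1}.

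The map $\sigma$ lifts to an antilinear map of $\cL$ with square $-1$, and hence to $E$. For $s=\frac12$, the bundle $E$ has a Hermitian--Einstein metric, unique up to scale, by \cite{UY} and its orbifold version \cite{Fau}. By uniqueness the lift of $\sigma$ is antiunitary. So $\mathfrak{su}(E)$ descends to an $\SO(3)$-bundle $P_\orb$ over $M_\orb$, with an instanton $A_\orb$.

\emph{The group $Q_8$ acts trivially on the fibre of $P_\orb$ at $p$.} Indeed, $E$ is the trivial bundle near $p$, and an antiunitary map of $\CC^2$ with square $-1$ commutes with $\mathfrak{su}(2)$.

We define ideal instantons on $M_\orb$ as before, with $p\in S$. In particular their holonomy around $p$ is not prescribed.

\begin{prop}\label{prop:orb}
For $s=\frac12$, the only ideal instanton of type $P_\orb$ is $(A_\orb,0)$, and it is non-degenerate. For $s=\frac9{10}$ there is none.
\end{prop}

\begin{proof}
On $X$, the complexification of $\frD_{A_\orb}$ is the Dolbeault--Dirac operator of $\End_0E$. It is invertible by Lemma \ref{lem:coh}.

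Let $(A,Z)$ be an ideal instanton of type $P_\orb$, and pull it back to $X$. Then $T$ represents $\Delta_0$. This class has type $(2,2)$, so $T(\re\theta)=0$. By (d), the curvature of $A$ is primitive of type $(1,1)$, and $Z$ is carried by complex planes. For smooth connections this argument is due to Lewis \cite{Lew}.

The condition on $w_2$ allows us to lift $A$ to a Hermitian--Einstein connection on a rank two bundle over $X\setminus S$ with determinant $\cO(-D)$. Bando and Siu \cite[Theorem 2]{BS} prove that such a bundle, with square integrable curvature and $\cH^4(S)<\infty$, extends to a reflexive sheaf $\cE$. They also prove that local sections of $\cE$ are bounded, and that the metric is smooth wherever $\cE$ is locally free. These are local statements, and at $p$ we apply them in the orbifold chart. The sheaf $\cE$ is semistable, because a destabilizing line subsheaf would give a bounded section with strictly subharmonic squared norm.

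Let $\alpha,\beta$ be very ample classes, represented by Fubini--Study forms. By Crofton's formula, $\int q(A)\wedge\alpha\wedge\beta$ is the average of $\int q(A)$ over the complete intersection surfaces in the class $\alpha\beta$. Almost all of these avoid $p$ and the singular set of $\cE$, which has dimension at most one. So the integral is $\Delta(\cE)\alpha\beta$. Since $Z(\alpha\wedge\beta)\ge0$, we get $\Delta(\cE)\alpha\beta\le\Delta_0\alpha\beta$. Passing to limits, we see that $\cE$ is subordinate.

By Proposition \ref{prop:class}, $s=\frac12$ and $\cE$ is a twist of $E$. So, on $X$, the connection $A$ is isomorphic to the one on $\mathfrak{su}(E)$. Then $Z(\Omega^s)=0$, that is, $Z=0$. As $E$ is stable and $X\setminus p$ is simply-connected, this connection has holonomy $\SO(3)$ and no automorphisms. So it admits only one lift of $\sigma$, and $A\cong A_\orb$.
\end{proof}

\section{The manifold $M$}

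Proposition \ref{prop:X} verifies the hypotheses of Joyce's construction \cite[Condition 5.1]{J1}. We resolve $p$ with the ALE space $N$ called $X_2$ in \cite[\S4.2]{J1}, scaled by a small parameter $t$. This space is the quotient of the total space of $K_{\PP^3}$ by a free antiholomorphic involution. It has $b^1(N)=b^2(N)=0$, and the map $\pi_1(S^7/Q_8)\to\pi_1(N)$ is onto. Its torsion-free structure $\Omega_N$ differs from the flat one $\Omega_e$ by $O(|x|^{-8})$ at infinity.

\begin{thm}[Joyce {\cite[\S5]{J1}}]\label{thm:joyce}
The resolution $M$ is simply-connected. For small $t$ it carries torsion-free structures $\Omega^s_t$ with holonomy $\Spin(7)$, obtained by gluing $t^4\Omega_N$ to $\Omega^s$ and correcting the torsion.
\end{thm}

Since $b^2(M_\orb)=b^2(N)=0$, we have $H^2(M,\ZZ)=0$. We need some further properties of the construction. There is a radius function $\rho:M\to[t,r_0]$, equal to the distance from $p$ on the neck and comparable to $t$ on the glued-in core. Write $W_r=\{\rho<r\}$. The set $W_{r_0}$ is identified with a domain in $N$.
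\begin{enumerate}
\item[(J1)] On $W_{r_0}$ we have $|\Omega^s_t-t^4\Omega_N|\le C(t^{1/3}+\rho)$.
\item[(J2)] As $t\to0$, $\Omega^s_t\to\Omega^s$ smoothly on compact subsets of $M_\orb\setminus p$. The geometry is uniformly bounded at the scale $\rho$, and the rescalings at points with $\rho\to0$ subconverge smoothly to $N$ or to $(\RR^8\setminus0)/Q_8$.
\item[(J3)] For fixed small $t$, the structure $\Omega^s_t$ depends continuously on $s\in[\frac12,\frac9{10}]$.
\end{enumerate}
The glued form has these properties by its definition, with gluing data chosen continuously in $s$. The correction is determined by an anti-self-dual $4$-form $\gamma$, with $\|\gamma\|_{C^0}\le Ct^{1/3}$, which solves a first order elliptic equation $d\gamma=d\phi+dF(\gamma)$ with $F$ vanishing to second order \cite[\S\S13.6--13.7]{J2}. This gives (J1), and (J2) follows from interior estimates at the scale $\rho$. The form $\gamma$ is constructed there as the limit of a sequence of solutions of linear equations. Each term depends continuously on $s$, and the sequence converges geometrically, uniformly in $s$. With elliptic regularity this gives (J3).

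Since $P_\orb$ has trivial isotropy at $p$, it defines a bundle $P\to M$ which is trivialized over $W_{r_0}$. The pull-back of $w_2(P)$ to $D$ is $\kappa$ modulo $2$, so $w_2(P)\ne0$.

Let $s=\frac12$ for the rest of this section. In a radial gauge at $p$ we have $A_\orb=d+a_0$, with $|a_0|\le C\rho$ and $|\nabla a_0|\le C$. Cutting off $a_0$ at the scale $t$ gives a connection $\tilde A$ on $P$ with uniformly bounded curvature. By (J2),
\begin{equation}\label{eq:error}
 \|\pi_7F_{\tilde A}\|_{L^{10}}\to0\qquad\text{as }t\to0 .
\end{equation}

\begin{lemma}\label{lem:lin}
For small $t$ the operator $\frD=\frD_{\tilde A}$ is invertible, and $\|a\|_{L^\infty}\le C\|\frD a\|_{L^{10}}$ with $C$ independent of $t$. The same holds for $\frD^*$.
\end{lemma}

\begin{proof}
The metrics are Ricci-flat, with bounded diameter and with volume bounded below. So their Sobolev constants are uniformly bounded. The operator $\frD$ is the twisted Dirac operator. As the scalar curvature vanishes, $\frD^*\frD-\nabla^*\nabla$ involves only $F_{\tilde A}$ and is uniformly bounded.

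Suppose that $t_n\to0$, $\|a_n\|_{L^2}=1$ and $\|\frD a_n\|_{L^2}\to0$. Then $a_n$ is bounded in $W^{1,2}$ and in $L^{8/3}$, so no $L^2$-mass concentrates at $p$. A subsequence converges to a non-zero $W^{1,2}$ solution of $\frD_{A_\orb}a=0$ on $M_\orb\setminus p$. It extends over $p$, which contradicts Proposition \ref{prop:orb}. Hence $\|a\|_{L^2}\le C\|\frD a\|_{L^2}$. The same argument applies to $\frD^*$, so $\frD$ is invertible.

Pairing the Weitzenb\"ock formula with $|a|^{k-2}a$ and integrating by parts gives
\[
 \int\big|\nabla|a|^{k/2}\big|^2\le Ck^4\int\big(|a|^k+|\frD a|^2|a|^{k-2}\big),\qquad k\ge2 .
\]
Since $10>\dim M$, Moser iteration yields $\|a\|_{L^\infty}\le C(\|\frD a\|_{L^{10}}+\|a\|_{L^2})$, and likewise for $\frD^*$.
\end{proof}

\begin{lemma}\label{lem:glue}
There is $c>0$ such that, for small $t$, the bundle $P$ carries a non-degenerate instanton $A_t$, and every instanton $\tilde A+a$ with $\|a\|_{L^\infty}+\|d_{\tilde A}^*a\|_{L^{10}}\le c$ is gauge equivalent to $A_t$.
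\end{lemma}

\begin{proof}
Together with the condition $d_{\tilde A}^*a=0$, the instanton equation reads
\[
 a=-\frD^{-1}\big(0,\ \pi_7F_{\tilde A}+\pi_7(a\wedge a)\big).
\]
By Lemma \ref{lem:lin} and \eqref{eq:error}, the right side is a contraction on a ball of fixed radius in $L^\infty$. Its fixed point $a_t$ is smooth, and $\|a_t\|_{L^\infty}\to0$. So $A_t=\tilde A+a_t$ is non-degenerate.

It remains to put $\tilde A+a$ in Coulomb gauge. Write $d=d_{\tilde A}$. For $\chi\in\Omega^0(\ad P)$ we have $\frD^*(\chi,0)=d\chi$ and $\frD(d\chi)=(d^*d\chi,[\pi_7F_{\tilde A},\chi])$. So Lemma \ref{lem:lin} and \eqref{eq:error} give
\[
 \|\chi\|_{L^\infty}+\|d\chi\|_{L^\infty}\le C\|d^*d\chi\|_{L^{10}} .
\]
The Coulomb condition for the transform of $\tilde A+a$ by $\exp\chi$ has the form $d^*d\chi=-d^*a+J(\chi)$. Here $J$ is a smooth expression with
\[
 |J(\chi)|\le C|\chi|\big(|d^*d\chi|+|d^*a|\big)+C|d\chi|\big(|d\chi|+|a|\big),
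\]
and with the corresponding Lipschitz bound. For small $c$, the contraction principle gives a solution with $\|d^*d\chi\|_{L^{10}}\le Cc$. The transformed connection lies in the ball above, so it equals $A_t$.
\end{proof}

\section{Non-invariance of the count}

We must now show that no other ideal instanton appears on $M$. The danger is that energy might hide in the core, whose volume tends to zero. The following lemma rules this out, using that $P$ is trivial there.

\begin{lemma}\label{lem:mono}
For small $t$, every ideal instanton of type $P$ for $\Omega^s_t$ satisfies $\mu(M)\le C$ and
\[
 r^{-4}\mu(W_r)\le C\,r_1^{-4}\mu(W_{r_1})\qquad\text{for }t\le r\le r_1\le r_0 .
\]
\end{lemma}

\begin{proof}
The number $\mu(M)=-\langle p_1(P)\cup[\Omega^s_t],[M]\rangle$ is bounded, because $P$ has connections with uniformly bounded curvature.

On $N$, radial integration from infinity lets us write $\Omega_N=d\varphi+\psi$, where $\psi$ is closed with compact support and $\varphi=\frac14|x|\,\iota_{\partial_r}\Omega_e+O(|x|^{-7})$. We have $T(\psi)=0$, since $P$ is trivial over $W_{r_0}$. Let $\ell$ be a large constant, and let $f(\rho)$ be a cut-off function supported in $W_{r_0}$ and equal to $1$ on $W_{\ell t}$. Then $T(f\Omega_N)=-T(df\wedge\varphi)$. By (J1), (a) and (b), for $\ell t\le r\le r_0$ we get
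\[
 \mu(W_r)\le\big(1+C\vartheta(r)\big)\,\frac r4\,\frac d{dr}\mu(W_r),\qquad \vartheta(r)=t^{1/3}+r+\frac tr .
\]
Here we have taken $r_0$ small. The integral $\int_t^{r_0}\vartheta(r)\,dr/r$ is bounded independently of $t$. Integrating gives the estimate for $r\ge\ell t$, and the remaining range only changes $C$.
\end{proof}

\begin{prop}\label{prop:M}
Let $t$ be small enough. For $s=\frac12$, the only ideal instanton of type $P$ is $(A_t,0)$. For $s=\frac9{10}$ there is none.
\end{prop}

\begin{proof}
Fix one of the two values of $s$. Let $(A_n,Z_n)$ be ideal instantons of type $P$ for $\Omega^s_{t_n}$, with $t_n\to0$. It suffices to show that $s=\frac12$ and that a subsequence consists of the pairs $(A_{t_n},0)$.

\emph{Step 1: the limit on the orbifold.} By Lemma \ref{lem:cpt}, a subsequence converges on $M_\orb\setminus p$ to an ideal instanton $(A,Z)$ of finite total energy. The condition on $w_2$ passes to the limit. A closed orbifold $4$-form is a bounded pointwise limit, off $p$, of cohomologous closed forms that vanish near $p$. So the condition on $p_1$ also passes to the limit, and $(A,Z)$ is of type $P_\orb$. By Proposition \ref{prop:orb}, $s=\frac12$ and $(A,Z)=(A_\orb,0)$. Hence $A_n\to A_\orb$ smoothly on all compact subsets of $M_\orb\setminus p$.

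\emph{Step 2: smallness near the core.} By Lemma \ref{lem:mono}, $\mu_n(W_r)\le Cr^4$, so no energy concentrates at $p$. Since $A_\orb$ has bounded curvature, $\limsup_n\mu_n(W_r)\le Cr^8$. Using Lemma \ref{lem:mono} again,
\[
 \limsup_n\ \sup_{t_n\le r'\le r}(r')^{-4}\mu_n(W_{r'})\le Cr^4 .
\]
We apply Lemma \ref{lem:eps} at the scale $\rho$. It shows that, for large $n$, the connection $A_n$ extends smoothly to a bundle $P_n$ over all of $M$. It also shows that $\rho^2|F_{A_n}|$ is as small as we like on $W_r$, provided that $r$ is small and $n$ is large.

Cover $W_r$ by a chain of pieces, namely the core $W_{4\ell t_n}$ and the annuli $\{r'<\rho<4r'\}$, where $r'\geq\ell t_n$ runs through dyadic values and $\ell$ is large. On each piece, rescaled to unit size, $A_n$ is close to a flat connection. There are finitely many flat connections on $S^7/Q_8$ up to isomorphism, so the same one occurs on all the annuli. It is trivial, since it is trivial on the outermost annulus by Step 1. It is then trivial on the core too, because $\pi_1(S^7/Q_8)\to\pi_1(N)$ is onto.

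\emph{Step 3: $\sup_M\rho^{1/2}|F_{A_n}|$ is bounded.} Suppose not, and let $x_n$ be points where the supremum is attained. By Step 1, $\rho(x_n)\to0$. Rescale the metric by $\rho(x_n)^{-2}$, and normalize the curvature to have norm one at $x_n$. By Step 2, the connections subconverge to the trivial connection. By elliptic estimates, the normalized curvatures subconverge to a non-zero, closed and coclosed $\mathfrak{so}(3)$-valued $2$-form $\alpha$ with $|\alpha|\le C\rho^{-1/2}$. It is defined on $(\RR^8\setminus0)/Q_8$ or on $N$.

In the first case the components of $\alpha$ are harmonic functions on $\RR^8\setminus0$. They extend over $0$ and decay at infinity, so they vanish. In the second case, the Bochner formula and the barrier $|x|^{-5}$ show that $\alpha=O(|x|^{-5})$, so $\alpha\in L^2$. Closed and coclosed $L^2$ two-forms on an ALE space inject into $H^2$ \cite[\S8.4]{J2}, and $H^2(N,\RR)=0$. In both cases we have a contradiction.

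\emph{Step 4: comparison with $\tilde A$.} By Step 3 and elliptic estimates, on each rescaled piece the curvature and its derivatives are $O(\rho^{3/2})$. The pieces have $b^1=0$, and $A_n$ is close to the trivial connection on them. So the Coulomb gauges of \cite{Uhl} give trivializations in which the connection form satisfies
\begin{equation}\label{eq:gauge}
 |a|+\rho|\nabla a|\le C\rho^{1/2}.
\end{equation}
The transition functions $g$ then satisfy $|dg|+\rho|\nabla dg|\le C\rho^{1/2}$. We multiply the trivializations by constants, one after another, to arrange that $|g-1|\le C\rho^{3/2}$. Cutting off $\log g$ gives a single trivialization over $W_r$ satisfying \eqref{eq:gauge}, with $C$ independent of $r$ and $n$.

On $\{\rho\ge r/4\}$, Step 1 gives isomorphisms $P_n\cong P$ under which $A_n-\tilde A\to0$ smoothly. We join them to the trivialization over $W_r$ in the same way. The result is an isomorphism $P_n\cong P$ over $M$, under which $A_n=\tilde A+a_n$ and
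\[
 \limsup_n\big(\|a_n\|_{L^\infty}+\|d_{\tilde A}^*a_n\|_{L^{10}}\big)\le C\big(r^{1/2}+r^{3/10}\big).
\]
Taking $r$ small, Lemma \ref{lem:glue} shows that $A_n$ is gauge equivalent to $A_{t_n}$ for large $n$. Then $q(A_n)$ already represents $-p_1(P)$. So $Z_n(\Omega^s_{t_n})=0$, that is, $Z_n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a small $t$, and put $\Omega_\tau=\Omega^s_t$ with $s=\frac12+\frac25\tau$. By Theorem \ref{thm:joyce} and (J3), this is a path of torsion-free structures with holonomy $\Spin(7)$. Parts (1) and (2) are Proposition \ref{prop:M}.

For (3), let $\Omega'_n\to\Omega_j$ in $C^\infty$, where $j=0$ or $1$, and let $(A_n,Z_n)$ be ideal instantons of type $P$ for $\Omega'_n$. By (a), their energy is at most $2T_n(\Omega_j)$ for large $n$. This number is independent of $n$, because $\Omega_j$ is closed. By Lemma \ref{lem:cpt}, a subsequence converges to an ideal instanton of type $P$ for $\Omega_j$.

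Hence $j=0$, the limit is $(A_t,0)$, and $A_n\to A_t$ smoothly on all of $M$. So for large $n$ the connection $A_n$ lives on $P$, which gives $Z_n(\Omega_0)=0$ and thus $Z_n=0$. By the implicit function theorem, every structure near $\Omega_0$ has exactly one instanton near $A_t$ up to gauge, and this instanton is non-degenerate. This proves (3).
\end{proof}

Corollary \ref{cor:noinv} follows at once, since such a function would be $1$ at $\Omega_0$ and $0$ at $\Omega_1$.

\begin{remark}
The theorem also shows that compactness fails along every path of $\Spin(7)$-structures from $\Omega_0$ to $\Omega_1$. All connections on $P$ are irreducible, so a compact parametrized moduli space would make the degrees modulo $2$ at the two ends agree.

We expect, but have not proved, the following description of the degeneration along our path. Near $s^3=\frac12$, the bundle $E$ is destabilized by the sequence
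\[
 0\to\cO(-Y)\to E\to I_\Gamma(Y-D)\to0 ,
\]
so energy should concentrate along $\Gamma/\sigma$. On $M$ this should be the bubbling of $A_t$ along a Cayley $4$-sphere, leaving an irreducible instanton of negative virtual dimension. That would explain why nothing is left at either end to record the jump.
\end{remark}

\end{document}
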